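# Computing All Equations of Context-free Families of String Diagrams

Claude

*Autonomous unpublished manuscript*

## Abstract

A context-free grammar of string diagrams, interpreted in finite-dimensional vector spaces, describes an infinite set of tensors. Such a family can be rewritten using known equations, and a single proposed equation can be tested by linear algebra. Neither method tells us which equations the family satisfies.

We prove that all of its polynomial equations can be computed. More precisely, we give an algorithm for the Zariski closure of the set generated by any finite system of multilinear operations with algebraic coefficients.

A special case is the computation of all polynomial invariants of affine programs with recursive procedures. This problem was recorded as open, with solutions known for programs without recursion and for one-counter languages. We also compute the exact worst-case error of a context-free family of quantum circuits on a fixed register, and we decide whether a weighted tree automaton can be determinised.

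## 1 Introduction

A string diagram whose wires are interpreted as finite-dimensional vector spaces denotes a tensor. A recursive construction gives an infinite family of diagrams, and therefore an infinite set of tensors. Kissinger and Zamdzhiev [10] proposed to describe such families by context-free graph grammars, and Zamdzhiev's thesis [18] shows how to rewrite these grammars soundly.

Rewriting only propagates equations which we already have. To go further, the thesis suggests induction over grammars, and abstract interpretation in a domain which is left to be found. Both need a property for each nonterminal which is preserved by the productions and is strong enough to imply the statement of interest. Systems of polynomial equations in the entries of a tensor are natural properties of this kind. They can say that two diagrams are equal, that they are proportional, or that a state is a product state.

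For example, consider all binary trees whose inner nodes are the spider

$$((u_0,u_1),(v_0,v_1))\mapsto(u_0v_0,\ u_1v_1)$$

and whose leaves are the state $(2,2^m)$. Their values are the vectors $(2^j,2^{mj})$ with $j\ge1$. The equations of this family are the multiples of $u_1-u_0^m$. So even in dimension two there is no fixed degree at which a search for equations may stop.

The strongest polynomial property of a family is its *Zariski closure*, the smallest set defined by polynomial equations which contains it. Equations up to a prescribed degree can be found by linear algebra [12]. The whole closure is much harder to obtain. Derksen, Jeandel and Koiran [7] computed it for finitely generated groups of matrices. Hrushovski, Ouaknine, Pouly and Worrell [8] computed it for finitely generated semigroups, which covers families described by regular languages. The most recent work we know of is by Ait El Manssour, Naraghi, Shirmohammadi and Worrell [1]. They solve the problem for one-counter languages, prove it unsolvable for indexed languages, and leave context-free languages open.

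We solve it for context-free languages of words and, more generally, of diagrams.

**Main theorem.** *Given a context-free family of string diagrams and an interpretation of its generators by tensors with algebraic entries, one can compute a finite generating set for the ideal of all polynomial equations satisfied by the family.*

The difficulty is branching. Each node on a branch of a derivation tree acts as a linear map, but this map depends on the values of the neighbouring subtrees. There are infinitely many such maps, and they depend on the very set we are trying to compute. We therefore study monoids of matrices which need not be finitely generated. Once certain inverses have been added, every long product in such a monoid can be shortened using finitely many matrices and finitely many groups. Applying this to a smallest tree with a given value bounds the height of that tree.

Section 2 gives the background and states the problem. Section 3 proves the shortening theorem for monoids. Section 4 proves the main theorem. Section 5 contains the applications, including one to the B-ESG grammars of [18], and Section 6 discusses future work.

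## 2 Background

We first describe the semantics of a grammar, and then list the facts from algebraic geometry which we shall use. Throughout, $K\subset\mathbb C$ is a number field, given as part of the input.

### 2.1 Families and their values

**Definition 2.1 (Multilinear grammar).** A *multilinear grammar* over $K$ has finitely many nonterminals, a space $V_X=\mathbb C^{d_X}$ for each nonterminal $X$, and finitely many productions

$$X\to f(Y_1,\dots,Y_m),\qquad m\ge0.$$

Here $f:V_{Y_1}\times\dots\times V_{Y_m}\to V_X$ is multilinear with coefficients in $K$. If $m=0$, then $f$ is a vector.

The *value* of a derivation tree is obtained by applying the maps $f$ from the leaves upwards. We write $S_X$ for the set of values of trees derived from $X$, and $Z_X$ for its Zariski closure in $V_X$.

**Example 2.2.** Let each nonterminal be a box with fixed inputs and outputs. Let each production replace a box by a diagram made of generators and further boxes. These are the hyperedge replacement grammars, which on string graphs are as expressive as vertex replacement grammars [18, Chapter 3]. Take $V_X$ to be the space of tensors with the inputs and outputs of $X$. Contracting the diagram of a production is multilinear in the tensors placed in its boxes, so we obtain a multilinear grammar.

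An equational schema consists of two grammars with corresponding productions. Taking direct sums of the spaces and of the maps gives one multilinear grammar whose values are pairs of corresponding tensors. Pairing a grammar with its complex conjugate in this way also allows equations which involve conjugation.

**Problem 2.3 (Closure).** Given a multilinear grammar and a nonterminal $X$, compute generators for the ideal of polynomials which vanish on $S_X$.

### 2.2 Algebraic sets and groups

Unless we say otherwise, topological terms refer to the Zariski topology. We use the following known facts.

**(F1)** For algebraic sets and polynomial maps with algebraic coefficients, one can compute products, finite unions, intersections, closures of images, dimensions and vanishing ideals, and one can decide inclusion [6].

**(F2)** A nonempty closed subsemigroup $H$ of an algebraic group is a subgroup. Indeed, for $g\in H$ the chain of closed sets $H\supseteq gH\supseteq g^2H\supseteq\cdots$ stabilises, so $gH=H$.

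**(F3)** The closure of a subgroup of $\mathrm{GL}_r(K)$ is an algebraic group defined over $K$. Its identity component is defined over $K$, is normal, and has finite index. If $N$ is a closed normal subgroup of a linear algebraic group $G$, and both are defined over $K$, then $N$ is the kernel of a representation $G\to\mathrm{GL}_m$ defined over $K$ [5, §1 and Theorem 5.6].

**(F4)** The orders of the finite subgroups of $\mathrm{GL}_m(K)$ are bounded in terms of $m$ and $K$ (Minkowski and Schur; see [17]).

**(F5)** Given finitely many invertible matrices with algebraic entries, one can compute the closure of the group they generate [7].

### 2.3 Stable matrices

A square matrix $E$ is *stable* if $\operatorname{rank}E^2=\operatorname{rank}E$. The whole space is then the direct sum of $\operatorname{im}E$ and $\ker E$, and

$$H(E)=\{g:\ \operatorname{im}g=\operatorname{im}E,\ \ker g=\ker E\}$$

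is a group under multiplication. If $E$ has rank $r$ and entries in $K$, then restriction to $\operatorname{im}E$ identifies $H(E)$ with $\mathrm{GL}_r$ over $K$. We allow $r=0$, in which case the group is trivial.

For $g\in H(E)$, we write $g^{-1}$ for its inverse in this group. For a finite set $T\subseteq H(E)$, we write $G(T)$ for the closure in $H(E)$ of the group generated by $T$.

## 3 Monoids of matrices

In this section we prove that long products of matrices can be shortened. Grammars play no role yet.

**Definition 3.1 (Saturated monoid).** A monoid $\mathcal M\subseteq K^{n\times n}$, containing the identity matrix, is *saturated* if $E^{-1}\in\mathcal M$ for every stable $E\in\mathcal M$. In that case $\Gamma_E=\mathcal M\cap H(E)$ is a group.

We fix a saturated monoid $\mathcal M$ for the rest of the section. It need not be finitely generated.

### 3.1 Linked matrices

The exterior power $\Lambda^r$ preserves products, and $\Lambda^rM\ne0$ iff $\operatorname{rank}M\ge r$. If $A$ has rank exactly $r$, then $\Lambda^rA$ has rank one. We write

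$$\Lambda^rA=e_A\varphi_A,$$

where $e_A$ is a column and $\varphi_A$ is a row, both of length $\binom nr$.

**Lemma 3.2.** *Let $A_1,\dots,A_k$ have rank $r$, and let $P_1,\dots,P_{k-1}$ be arbitrary matrices. The following are equivalent:*

1. *$A_1P_1A_2\cdots P_{k-1}A_k$ has rank $r$.*
2. *Every scalar $\varphi_{A_i}(\Lambda^rP_i)e_{A_{i+1}}$ is nonzero.*
3. *Every product $A_iP_iA_{i+1}$ has rank $r$.*

*Proof.* The product in (1) has rank at most $r$. Its $r$-th exterior power is $e_{A_1}\varphi_{A_k}$ multiplied by all the scalars in (2). So (1) and (2) are equivalent. The case $k=2$ shows that (2) and (3) are equivalent. ∎

**Definition 3.3 (Linked matrices).** For $A,B\in\mathcal M$ of the same rank $r$, write $A\to B$ if $APB$ has rank $r$ for some $P\in\mathcal M$. We call $A$ and $B$ *linked* if $A\to B$ and $B\to A$.

By Lemma 3.2, the relation $\to$ is transitive. Being linked is therefore an equivalence relation on the matrices $A$ with $A\to A$. We call its equivalence classes simply *classes*.

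**Lemma 3.4.**

1. *There are at most $2^n$ classes.*
2. *Every class contains a stable matrix.*
3. *There is a finite set $\mathcal P\subseteq\mathcal M$ such that every instance of $A\to B$ is witnessed by some $P\in\mathcal P$.*

*Proof.* (1) Take representatives $A_1,\dots,A_m$ of distinct classes of rank $r$. The relation $\to$ partially orders the classes, so we can number them in such a way that $A_i\to A_j$ implies $i\le j$. Choose $P_j\in\mathcal M$ witnessing $A_j\to A_j$. The $m\times m$ matrix with entries

$$\varphi_{A_i}\bigl((\Lambda^rP_j)e_{A_j}\bigr)$$

is triangular with nonzero diagonal. It factors through a space of dimension $\binom nr$, so $m\le\binom nr$. Summing over $r$ gives the bound.

(2) Suppose that $A$ and $APA$ have rank $r$, and put $E=AP$. Then $E$ has rank $r$. Also, $\Lambda^r(APAP)$ is a nonzero multiple of $\Lambda^r(AP)$, so $E$ is stable. The products $EA=APA$ and $APE=E^2$ show that $E$ and $A$ are linked.

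(3) Choose a finite $\mathcal P$ such that, for each $r\le n$, the sets $\Lambda^r\mathcal P$ and $\Lambda^r\mathcal M$ have the same linear span. If the linear form $Q\mapsto\varphi_AQe_B$ is nonzero somewhere on $\Lambda^r\mathcal M$, then it is nonzero somewhere on $\Lambda^r\mathcal P$. ∎

### 3.2 Shortening long products

The next lemma replaces whatever lies between two linked matrices by three factors.

**Lemma 3.5.** *Let $A$, $B$ and a stable matrix $E$ lie in one class of rank $r$. Let $D\in\mathcal M$ be such that $ADB$ has rank $r$. Then*

$$ADB=A\,P\,g\,Q\,B$$

*for some $P,Q\in\mathcal P$ and $g\in\Gamma_E$.*

*Proof.* Choose $P,Q\in\mathcal P$ and $P',Q'\in\mathcal M$ such that $APE$, $EQB$, $EP'A$ and $BQ'E$ all have rank $r$. Put

$$a=EP'APE,\qquad b=EQBQ'E,\qquad d=EP'ADBQ'E.$$

These matrices have rank $r$ by Lemma 3.2. Each begins and ends with $E$, so each has the image and the kernel of $E$. Thus $a,b,d\in\Gamma_E$. Define

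$$g=Ea^{-1}d\,b^{-1}E\in\Gamma_E.$$

Then

$$EP'\,(APgQB)\,Q'E=a\,a^{-1}d\,b^{-1}b=d=EP'\,(ADB)\,Q'E.$$

It remains to cancel the outer factors. Since $EP'A$ has the same rank as $A$, the map $EP'$ is injective on $\operatorname{im}A$. Hence

$$APgQ\,(BQ'E)=AD\,(BQ'E).$$

Since $BQ'E$ has the same image as $B$, the maps $APgQ$ and $AD$ agree on $\operatorname{im}B$. This is the required equality. ∎

We can now prove the main result of this section.

**Theorem 3.6.** *For every $n$ there is a number $N(n)$ with the following property. Every saturated monoid $\mathcal M\subseteq K^{n\times n}$ has a subset*

$$\mathcal U=\mathcal P\cup\Gamma_{E_1}\cup\dots\cup\Gamma_{E_k},$$

*with $\mathcal P$ finite and $k\le2^n$, such that in any product $C_1\cdots C_{N(n)}$ of elements of $\mathcal M$, some run of at least four consecutive factors can be replaced by three elements of $\mathcal U$ without changing the product.*

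*Proof.* Take $\mathcal P$ and one stable matrix from each class, as in Lemma 3.4. Put $m=2^n+1$.

Colour each pair $i<j$ in $\{0,\dots,N(n)\}$ by the rank of $C_{i+1}\cdots C_j$. There are at most $n+1$ colours. By Ramsey's theorem, we can choose $N(n)$ so that there is always a monochromatic set of size $6m+1$. Such a set cuts out $6m$ consecutive nonempty blocks of factors, and every product of one or more consecutive blocks has the same rank $r$.

Divide the blocks into $m$ groups of six. In the $i$-th group, let $B_i$ be the product of the first block and $A_i$ the product of the second. Since $B_iA_i$ has rank $r$, we have $\varphi_{B_i}e_{A_i}\ne0$.

The $m\times m$ matrix with entries $\varphi_{B_j}e_{A_i}$ has rank at most $\binom nr<m$. Its diagonal entries are nonzero, so it cannot be triangular. Hence $\varphi_{B_j}e_{A_i}\ne0$ for some $i<j$, and therefore $B_j\to A_i$.

Let $D$ be the product of all factors strictly between $A_i$ and $B_j$. There are at least four of them. The product $A_iDB_j$ has rank $r$, so $A_i\to B_j$ as well. Thus $A_i$ and $B_j$ are linked, and Lemma 3.5 allows us to replace $D$ by $PgQ$. ∎

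### 3.3 Dense subgroups

The groups $\Gamma_E$ need not be finitely generated. However, their closures are determined by finitely many elements. This is where we need a number field.

**Lemma 3.7.** *For every stable $E\in\mathcal M$ there is a finite $T\subseteq\Gamma_E$ with $\Gamma_E\subseteq G(T)$.*

*Proof.* Choose a finite $T_0\subseteq\Gamma_E$ for which $\dim G(T_0)$ is largest, and let $N$ be the identity component of $G(T_0)$. For every finite $T$ with $T_0\subseteq T\subseteq\Gamma_E$, the identity component of $G(T)$ contains $N$ and has the same dimension, so it equals $N$.

Every element of $\Gamma_E$ lies in such a $T$, so it normalises $N$. Thus $N$ is normal in the closure $G$ of $\Gamma_E$. By (F3), it is the kernel of a representation $\rho:G\to\mathrm{GL}_m$ defined over $K$.

For each $T$ as above, $N$ has finite index in $G(T)$. So $\rho(\langle T\rangle)$ is a finite subgroup of $\mathrm{GL}_m(K)$. By (F4), we can choose $T$ for which its order is largest. Adding an element of $\Gamma_E$ to $T$ does not enlarge this image, and hence

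$$\Gamma_E\subseteq\langle T\rangle N\subseteq G(T).\qquad∎$$

### 3.4 Related work

The division of a linear semigroup into finitely many classes, each governed by a group, is part of Okniński's structure theory [14]. Exterior powers and paths which preserve rank are central to the algorithm of [8], and factorisations by rank are used in [1]. Lemma 3.7 also follows from the bound on chains of algebraic groups in [13]. We have included proofs because we need the statements for monoids with infinitely many generators, and because we need the replacement in Theorem 3.6 to be strictly shorter.

## 4 Computing the closure

We now return to grammars. We first reduce to a single nonterminal and associate a saturated monoid with the grammar. We then bound the height of terms and give the algorithm.

### 4.1 Grammars with one nonterminal

**Lemma 4.1.** *The closure problem reduces to the case of one nonterminal.*

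*Proof.* Put $V=\bigoplus_X(V_X\oplus\mathbb C)$. For a production $X\to f(Y_1,\dots,Y_m)$, define an operation on $V$ as follows. Project the $j$-th argument to its component $(v_j,\lambda_j)$ in $V_{Y_j}\oplus\mathbb C$, and return

$$\bigl(f(v_1,\dots,v_m),\ \lambda_1\cdots\lambda_m\bigr)$$

in the summand of $X$. This operation is multilinear.

A term which is a derivation tree from $X$, with value $v$, now evaluates to $(v,1)$ in the summand of $X$. Every other term evaluates to $0$. So we recover $Z_X$ by intersecting the new closure with the hyperplane on which the extra coordinate of $X$ equals $1$. ∎

For the rest of this section, $F$ is a finite set of multilinear operations on $\mathbb C^n$ with coefficients in $K$. We write $S$ for the set of values of terms over $F$, and $Z$ for its closure. Each operation is continuous in each argument, so $Z$ is closed under $F$. It is therefore the least algebraic set which contains the constants and is closed under the other operations.

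### 4.2 The monoid of a grammar

Shortening one branch of a term changes the linear maps seen along other branches. In order to repeat the shortening, we need a monoid which contains these new maps too.

**Definition 4.2 (Saturation).** Let $(\hat S,\mathcal M)$ be the least pair of a set of vectors and a set of matrices such that:

1. $\hat S$ contains the constants of $F$, and $\mathcal M$ contains the identity.
2. If $f\in F$ and all but one of its arguments are fixed to vectors in $\hat S$, then the resulting linear map is in $\mathcal M$.
3. If $M,M'\in\mathcal M$ and $v\in\hat S$, then $MM'\in\mathcal M$ and $Mv\in\hat S$.
4. If $E\in\mathcal M$ is stable, then $E^{-1}\in\mathcal M$.

All entries lie in $K$, and both sets can be enumerated by an algorithm. The monoid $\mathcal M$ is saturated. By rules 2 and 3, the set $\hat S$ is closed under $F$, so it contains $S$.

Rule 4 may produce vectors which the grammar does not generate. The next lemma shows that they still satisfy all of its equations.

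**Lemma 4.3.** *We have $\hat S\subseteq Z$. Every matrix in $\mathcal M$ maps $Z$ into itself. So does every matrix in $G(T)$, for any stable $E\in\mathcal M$ and finite $T\subseteq\Gamma_E$.*

*Proof.* Let $\mathcal N$ be the set of all matrices $M$ with $MZ\subseteq Z$. It is a closed monoid. If $E\in\mathcal N$ is stable, then $\mathcal N\cap H(E)$ is a nonempty closed subsemigroup of $H(E)$. By (F2), it is a closed subgroup, so it contains $E^{-1}$.

The pair $(Z,\mathcal N)$ therefore satisfies all four rules, which gives $\hat S\subseteq Z$ and $\mathcal M\subseteq\mathcal N$. Finally, the closed subgroup $\mathcal N\cap H(E)$ contains $T$, so it contains $G(T)$. ∎

### 4.3 Terms of bounded height

For a set $\mathcal U$ of matrices, a *$\mathcal U$-term* is built from the operations in $F$ and from the matrices in $\mathcal U$, used as unary operations. Its *height* is the largest number of inner nodes on a path from the root to a leaf.

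**Theorem 4.4.** *Let $\mathcal U\subseteq\mathcal M$ be the set given by Theorem 3.6. Every vector in $S$ is the value of a $\mathcal U$-term of height less than $N(n)$.*

*Proof.* A vector $v\in S$ is the value of a term over $F$, and hence of a $\mathcal U$-term. Choose a $\mathcal U$-term with value $v$ and as few nodes as possible. All of its subterms have values in $\hat S$.

Suppose that some path from the root begins with $N(n)$ inner nodes. Each of these nodes determines a linear map of the argument which continues the path, once its other arguments are fixed to their values. By Definition 4.2, these maps $C_1,\dots,C_{N(n)}$ belong to $\mathcal M$. Moreover,

$$v=C_1\cdots C_{N(n)}\,w,$$

where $w$ is the value of the next subterm on the path.

By Theorem 3.6, at least four consecutive factors can be replaced by three matrices from $\mathcal U$. Delete the corresponding nodes, together with the subterms hanging off the path at those nodes, and insert three unary nodes in their place. The result is a $\mathcal U$-term with value $v$ and fewer nodes. This is a contradiction. ∎

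### 4.4 The algorithm

We do not know how to compute the set $\mathcal U$. It is enough that it exists, because we can recognise when a search has found the whole closure.

**Theorem 4.5.** *The closure problem for multilinear grammars over number fields is solvable by an algorithm.*

*Proof.* By Lemma 4.1, it suffices to compute $Z$. Enumerate $\mathcal M$ as an increasing union of finite sets $\mathcal M_1\subseteq\mathcal M_2\subseteq\cdots$. At stage $i$, do the following.

1. For each stable $E\in\mathcal M_i$, compute $G_{E,i}=G(\mathcal M_i\cap H(E))$. Let $\mathcal U_i$ be the union of $\mathcal M_i$ and these groups.
2. Compute the closure $Z_i$ of the set of values of $\mathcal U_i$-terms of height at most $i$.
3. If $Z_i$ contains the constants of $F$ and is closed under its other operations, output the ideal of $Z_i$ and stop.

Step 1 is effective by (F5). In step 2 there are finitely many shapes of terms, where each matrix node of a shape is marked by an element of $\mathcal M_i$ or by one of the groups. The values of one shape form the image of a product of groups under a polynomial map. So steps 2 and 3 are effective by (F1).

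By Lemma 4.3, we always have $Z_i\subseteq Z$. If the test in step 3 succeeds, then $Z_i$ contains $S$, and so $Z_i=Z$. The output is therefore correct.

For termination, write $\mathcal U=\mathcal P\cup\Gamma_{E_1}\cup\dots\cup\Gamma_{E_k}$ as in Theorem 3.6. For each $j$, let $T_j\subseteq\Gamma_{E_j}$ be the finite set given by Lemma 3.7. For some $i\ge N(n)$, the set $\mathcal M_i$ contains $\mathcal P$, all the $E_j$ and all the $T_j$. Then $\mathcal U\subseteq\mathcal U_i$, and Theorem 4.4 gives $S\subseteq Z_i$. Hence $Z_i=Z$, and the test succeeds. ∎

Together with Example 2.2, this proves the main theorem. The sets $Z_X$ are preserved by the productions, and they imply every true polynomial equation of the family. So the algorithm produces a single induction hypothesis which suffices for all such equations.

### 4.5 Related work

Testing one proposed equation is an instance of the equivalence problem for weighted tree automata, solved by Seidl [16]. Miller-Bakewell [11] gives a finite test for equations with separated !-boxes. The argument of [8] starts from a given set of generating matrices. Definition 4.2 and Theorem 4.4 are what allow us to treat generators which depend on the set being computed.

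Multilinearity cannot be dropped. If an operation may be an arbitrary polynomial map, then the closure is not computable [8].

## 5 Applications

We begin with recursive programs. We then treat two features of the families in [18], namely densely connected spiders and unbounded numbers of inputs and outputs. We finish with quantum circuits and tree automata.

### 5.1 Recursive programs

An *affine program* has finitely many rational variables, affine assignments and nondeterministic branching. We allow mutually recursive procedures acting on these variables.

**Corollary 5.1.** *Given a context-free language $L\subseteq A^*$ and a monoid morphism $\mu:A^*\to K^{d\times d}$, one can compute the closure of $\mu(L)$. Consequently, one can compute all polynomial invariants at every location of a recursive affine program.*

*Proof.* Interpret a production $X\to w_0Y_1w_1\cdots Y_mw_m$ as the multilinear map

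$$(M_1,\dots,M_m)\mapsto\mu(w_0)M_1\mu(w_1)\cdots M_m\mu(w_m),$$

and apply Theorem 4.5.

In a recursive program, the sequences of assignments along runs to a given location form a context-free language. Each assignment acts linearly on the vector of variables extended by a constant $1$. We compute the closure of the resulting set of matrices, apply it to the initial states, and use (F1). ∎

This answers the question left open in [1]. The proof also covers multiple context-free languages. We may assume that their productions use each component exactly once. If we represent a tuple $(w_1,\dots,w_k)$ by $\mu(w_1)\otimes\dots\otimes\mu(w_k)$, then each production is again multilinear.

### 5.2 B-ESG grammars

B-ESG grammars [10, 18] can generate complete graphs of spiders, so they go beyond Example 2.2. Such a grammar consists of a B-edNCE grammar, in which nonterminals are never adjacent, and a rule for decoding certain edges into fixed diagrams.

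Give each terminal vertex $v$ a weight function $\omega_v:\{1,\dots,q\}\to K$, determined by its label. Give each edge $e$ a $q\times q$ matrix $M_e$, determined by its label and those of its endpoints. For an encoding edge, this is the matrix of its decoded diagram. A terminal graph then has the value

$$\sum_{x}\ \prod_v\omega_v(x_v)\prod_{e=(u,v)}M_e(x_u,x_v),$$

where $x$ assigns an index to every vertex.

**Proposition 5.2.** *Suppose that every entry of every edge matrix is zero or a root of unity. Then one can construct a multilinear grammar with the same derivation trees, such that the value of the derived graph is a fixed coordinate of the value of the tree.*

*Proof.* Choose $\ell$ such that all nonzero entries are $\ell$-th roots of unity. Let $R$ be the finite quotient of $(\mathbb N,+)$ which identifies $a$ with $a+\ell$ for $a\ge1$. For each entry $z$, the power $z^a$ depends only on the class of $a$ in $R$.

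The *kind* of a neighbour of a nonterminal consists of its label, its index, and the set of labels and directions of its edges to that nonterminal. There are finitely many kinds. An *environment* $h$ records the number of neighbours of each kind, as an element of $R$.

Let $D$ be a terminal graph, with connection instructions, derived from a nonterminal. Substitute $D$ into an environment $h$ and keep the outside indices fixed. Let $\Phi_D(h)$ be the sum, over the indices of $D$, of the product of all factors belonging to vertices of $D$ and to edges which meet $D$. The edges created at an outside vertex depend only on its kind, so this is well defined. Thus $\Phi_D$ is a vector indexed by the finite set of environments.

Suppose that the first production has terminal vertices $U$ and nonterminals $y_1,\dots,y_m$, which derive $D_1,\dots,D_m$. Fix indices $x$ on $U$. Every neighbour of $y_i$ lies in $U$ or outside $D$, so the environment of $y_i$ is a function $h_i(h,x)$. No edge joins two different graphs $D_i$. Therefore

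$$\Phi_D(h)=\sum_x c(h,x)\prod_{i=1}^m\Phi_{D_i}\bigl(h_i(h,x)\bigr),$$

where $c(h,x)$ collects the factors of the vertices in $U$ and of the edges from $U$ to $U$ or to the outside. This expression is multilinear in the $\Phi_{D_i}$. The value of the whole graph is the coordinate of the empty environment. ∎

This is the usual dynamic programming over a graph grammar. The hypothesis holds for plain wires and for Hadamard wires, normalised to have entries $\pm1$. So Theorem 4.5 applies to the graphs underlying the local complementation and generalised bialgebra rules of the ZX-calculus, with arbitrary algebraic weights on the spiders.

### 5.3 Families with unbounded boundaries

Suppose that each production $p$ may also create some free wires, with joint space $W_p$. Its map then takes values in $V_X\otimes W_p$. In Proposition 5.2, this corresponds to leaving the indices of the new inputs and outputs unsummed.

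The value of a tree $t$ now lies in $V_X\otimes W_t$, where $W_t$ is the tensor product of the spaces at its nodes. Let $v_{t,w}\in V_X$ be its components in the standard basis of $W_t$, and put

$$\rho_t=\sum_w v_{t,w}v_{t,w}^{\dagger}.$$

**Corollary 5.3.** *The closure of the set of matrices $\rho_t$ is computable.*

*Proof.* Enlarge $K$ so that it is closed under conjugation. Let $f_{p,a}$ be the components of the map of $p$ in the standard basis of $W_p$. If $t$ has root $p$ and subtrees $t_1,\dots,t_m$, then

$$\rho_t=\sum_a\bigl(f_{p,a}\otimes\overline{f_{p,a}}\bigr)(\rho_{t_1},\dots,\rho_{t_m}).$$

This is a multilinear grammar, so Theorem 4.5 applies. ∎

In a rewrite pattern of [18], corresponding productions create the same free wires. For the direct sum of the two grammars, $\rho_t$ is then the matrix of inner products of the two sides. These inner products determine the pair up to a unitary on the boundary, and we can compute all polynomial relations between them.

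### 5.4 Quantum circuits

For unitary gates, the same method gives the closure in the Euclidean topology.

**Theorem 5.4.** *Let $L$ be context-free, and let $\mu$ send each letter to a $d\times d$ unitary matrix with algebraic entries. Then the Euclidean closure of $\mu(L)$ is semialgebraic, and a defining formula can be computed.*

*Proof.* Write the unitary matrices as real orthogonal matrices of twice the size, so that $K$ is real. Form the grammar of Corollary 5.1 and apply Lemma 4.1.

By induction on the rules of Definition 4.2, every nonzero vector in $\hat S$ has the form $(U,1)$ in one summand, with $U$ orthogonal. Likewise, every matrix in $\mathcal M$, other than zero and the identity, maps one summand onto one summand by

$$(M,\lambda)\mapsto(UMU',\lambda),$$

with $U,U'$ orthogonal, and kills the other summands. So every group $\Gamma_E$ acts orthogonally on $\operatorname{im}E$.

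Let $C$ be the Euclidean closure of $S$. The inverse of an orthogonal map is a limit of its positive powers. Using this in place of (F2), the proof of Lemma 4.3 shows that $\mathcal M$ preserves $C$.

Compact groups of real matrices are real algebraic [15]. Hence the real points of $G_{E,i}$ form the Euclidean closure of the group generated by $\mathcal M_i\cap H(E)$, and they preserve $C$ too.

Now run the algorithm of Theorem 4.5 using only real points, and omit the Zariski closure in step 2. Each stage produces a compact semialgebraic set $C_i\subseteq C$. Steps 2 and 3 are effective by quantifier elimination over the reals. If the test succeeds, then $C_i$ is compact and contains $S$, so $C_i=C$. For large $i$, Theorem 4.4 and Lemma 3.7 give $S\subseteq C_i$, and then the test does succeed. ∎

Suppose that $\mu$ and $\nu$ are two such interpretations, for example an ideal one and an approximate one, and that $L$ is nonempty. Applying the theorem to $\mu\oplus\nu$, we can compute

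$$\sup_{w\in L}\|\mu(w)-\nu(w)\|$$

exactly, as an algebraic number. We can also decide whether a measure-once quantum automaton accepts some word of $L$ with probability strictly above a given rational threshold. This was proved for $L=A^*$ in [4], which also uses the algebraicity of compact groups, and for linear context-free languages in [3].

### 5.5 Weighted tree automata

A *weighted tree automaton* over $K$ is a multilinear grammar with one nonterminal, together with a linear form which turns values into weights. It is *deterministic* if every operation sends each tuple of basis vectors to a multiple of a basis vector.

**Corollary 5.5.** *It is decidable whether a weighted tree automaton over a number field has an equivalent deterministic automaton. It is also decidable whether it takes finitely many weights.*

*Proof.* Compute the minimal automaton [9]. There, the value of a tree $t$ can be identified with the function which sends each context $c$ to the weight of $c[t]$.

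If an equivalent deterministic automaton exists, these functions lie on finitely many lines through the origin, one for each state. Conversely, suppose that $S$ lies on finitely many such lines. Choose one nonzero element of $S$ on each line which has one. Every operation sends a tuple of chosen vectors into $S$, and hence to zero or to a multiple of a chosen vector. Taking the chosen vectors as states gives an equivalent deterministic automaton.

The set $S$ lies on finitely many lines iff the closure of $\{\lambda z:\lambda\in\mathbb C,\ z\in Z\}$ has dimension at most one. The set of weights is finite iff the image of $Z$ under the linear form has finite closure. Both conditions are decidable by Theorem 4.5 and (F1). ∎

For automata on words, the first statement is due to Bell and Smertnig [2], who also obtain it by computing a closure of the set of values.

## 6 Conclusion and future work

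We have shown that every context-free family of string diagrams, interpreted by tensors with algebraic entries, has a computable strongest polynomial invariant. Algebraic sets are therefore an abstract domain in which these families can be analysed without missing any polynomial equation. The proof rests on one structural fact: after finitely many matrices and groups have been added as operations, every value is produced by a term of bounded height.

### 6.1 Future work: Complexity

We have no explicit bound on the running time. The height in Theorem 4.4 depends only on the dimension, but our proof does not say how far the enumeration must run before it meets the required matrices. An explicit bound on the degrees of the equations of $Z$ would reduce the whole computation to linear algebra.

### 6.2 Future work: Other fields

Lemma 3.7 fails over $\mathbb F_p(t)$. The group of upper unitriangular $2\times2$ matrices is infinite there, while all of its finitely generated subgroups are finite. We do not know whether the closure problem for multilinear grammars is solvable over such fields.
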